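\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{thmtools}
\usepackage[nameinlink, capitalize]{cleveref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Ranexp}{\R_{\mathrm{an},\exp}}
\newcommand{\pair}[2]{\langle #1, #2 \rangle}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

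\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title{The extremal length systole has finitely many local maxima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
    For every genus and number of punctures, we prove that the extremal length systole
    has only finitely many local maxima on the moduli space of Riemann surfaces. In
    particular, each local maximum is strict. The analogous theorems for lattices and for
    the hyperbolic systole rest on convexity, which is not available for extremal length.
    We use instead the Ax--Schanuel theorem for variations of Hodge structures. Along the
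    way, we show that extremal length is locally definable in an o-minimal structure.
    As a second application, we prove that in each genus only finitely many curves with
    simple Jacobian are local maxima of the Buser--Sarnak invariant.
\end{abstract}

\maketitle

\section{Introduction}

This paper applies the functional transcendence of periods to an extremal problem for
Riemann surfaces. Throughout, \(g\) and \(n\) satisfy \(2g-2+n > 0\) and \(3g-3+n > 0\),
and \(\cT_{g,n}\) and \(\cM_{g,n}\) are the Teichm\"uller and moduli spaces of Riemann
surfaces of genus \(g\) with \(n\) punctures. The function we study is the following.

\begin{definition}
    Let \(X \in \cT_{g,n}\).
    \begin{enumerate}
        \item A simple closed curve \(\gamma\) on \(X\) is {\bf essential} if it bounds
        neither a disk nor a once-punctured disk.
        \item The {\bf extremal length} of \(\gamma\) is
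        \begin{equation} \label{eq-extremal-length}
            \Ext_X(\gamma) = \sup_\rho \frac{\ell_\rho(\gamma)^2}{\area(\rho)},
        \end{equation}
        where \(\rho\) ranges over the measurable conformal metrics of finite positive
        area, and \(\ell_\rho(\gamma)\) is the infimum of the lengths of the curves
        homotopic to \(\gamma\).
        \item The {\bf extremal length systole} \(\sys(X)\) is the minimum of
        \(\Ext_X(\gamma)\) over all essential simple closed curves. The homotopy classes
        attaining it are the {\bf systoles} of \(X\).
    \end{enumerate}
\end{definition}

The model for such functions is the Hermite invariant of a lattice. Voronoi
\cite{voronoi08} proved that its local maxima are the perfect eutactic lattices, and that
there are finitely many in each dimension up to similarity. Schmutz \cite{schmutz93} and
Bavard \cite{bavard97, bavard05} extended the criterion and the finiteness theorem to the
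hyperbolic systole, and Akrout \cite{akrout03} showed that this systole is a topological
Morse function. All of these arguments use the convexity of the length functions. Convexity
forces a local maximum to be perfect, meaning that the differentials of the shortest
lengths affinely span the cotangent space, and a perfect local maximum is strict.

The extremal length systole was placed in this framework by Fortier Bourque,
Mart\'inez-Granado and Vargas Pallete \cite{fmv21}, who proved that the Bolza surface is
a strict local maximum in genus two. However, extremal length is not convex along
Teichm\"uller geodesics \cite{fortier-bourque-rafi18}, and the authors of \cite{fmv21}
expect Voronoi's criterion to fail: the sphere punctured at the vertices of a regular
octahedron is not perfect, yet they consider it likely to be a local maximum. This leaves
open the most basic question of the theory, whether the local maxima are finite in number,
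or even isolated. To our knowledge, this was known only when \(\cM_{g,n}\) has dimension
one, where it is a statement about plane lattices. Our main result answers it in general.

\begin{theorem}[=\Cref{finiteness}]
    The extremal length systole has finitely many local maxima on \(\cM_{g,n}\), and each
    of them is strict.
\end{theorem}

The heart of the matter is local, and it does not depend on which curves compete for
the minimum.

\begin{theorem}[=\Cref{local-finiteness}]
    Let \(\gamma_1, \dots, \gamma_k\) be essential simple closed curves, and let
    \(\kappa_1, \dots, \kappa_k\) be positive real numbers. The function
    \begin{equation*}
        X \mapsto \min_j \kappa_j \Ext_X(\gamma_j)
    \end{equation*}
    on \(\cT_{g,n}\) has only finitely many local maxima in any compact set.
\end{theorem}

A first obstacle is regularity. Extremal length is \(C^1\) \cite{gardiner-masur91}, and
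it is real analytic where the associated Jenkins--Strebel differential has simple zeros
(see \cite[\S 4]{liu-su12}). We need control near the remaining points as well, and we
obtain it in the following form.

\begin{proposition}[=\Cref{definability}]
    Let \(\gamma\) be an essential simple closed curve. Near every point of \(\cT_{g,n}\),
    the Jenkins--Strebel differential and the extremal length of \(\gamma\) are definable
    in the o-minimal structure \(\Ranexp\).
\end{proposition}

Our method also applies to the homological counterpart of \(\sys\). For a principally
polarized Abelian variety \(A\), let \(\mu(A)\) be the least squared Hodge norm of a
non-zero class in \(H^1(A, \Z)\). This is the invariant of Buser--Sarnak
\cite{buser-sarnak94}. On all of \(\cA_g\) it is governed by Voronoi theory
\cite{bavard97, bavard05}, but that argument does not apply to a subvariety which is not
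totally geodesic, such as the Jacobian locus for \(g \geq 4\).

\begin{theorem}[=\Cref{buser-sarnak-finiteness}]
    Let \(A \to B\) be a principally polarized Abelian scheme over a complex
    quasi-projective variety, whose moduli map has finite fibers. All but finitely many
    local maxima of \(b \mapsto \mu(A_b)\) lie on a positive-dimensional irreducible
    subvariety of \(B\) over which the fibers have a common non-zero isogeny factor.
\end{theorem}

\begin{corollary}[=\Cref{simple-jacobians}]
    For each \(g \geq 2\), only finitely many curves with simple Jacobian are local
    maxima of the Buser--Sarnak invariant on \(\cM_g\).
\end{corollary}

\subsection*{Proof outline}

Suppose that \Cref{local-finiteness} fails. By \Cref{definability}, there is then a real
analytic arc of local maxima. Attach to each point of the arc the Jenkins--Strebel
differentials \(q_j\) of the curves attaining the minimum, and let \(Y\) be the complex
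Zariski closure of the resulting arc. The square root \(\omega_j\) of \(q_j\) is an
algebraic section of a weight one variation of Hodge structures on \(Y\), and along the
arc its real part is a fixed integral class \(a_j\). Testing \eqref{eq-extremal-length}
with the flat metric of \(q_j\) gives a lower bound \(h_j\) for the extremal length of
\(\gamma_j\). This bound is a function of the periods of \(\omega_j\), and it is sharp
along the arc.

The main step is \Cref{critical-arcs}: if the \(h_j\) are constant and jointly critical
along a Zariski dense arc, then some \(\omega_j\) is flat on all of \(Y\). To prove it, we
pass to the product of \(Y\) with its complex conjugate, where the real conditions
satisfied by the arc become algebraic conditions on periods. The Ax--Schanuel theorem
\cite{bakker-tsimerman25, bcfn21} then upgrades criticality along \(Y\) to criticality
along the orbit of a reductive group. On this orbit the squared Hodge norms are convex, and
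the argument of Kempf--Ness \cite{kempf-ness79} on minimal vectors places some \(a_j\) in a
constant rational Hodge substructure. Ax--Schanuel has been used in a related way to bound
the rank of the Betti map \cite{acz20}. Closest to our use is \cite{gmst24}, where it is
combined with a maximum principle for Hodge norms to bound compact subvarieties of
\(\cA_g\).

Flatness is not yet a contradiction, since a surface can move while the absolute periods
of \(\omega_j\) stay fixed. But then its relative periods move. At a general nearby point
of \(Y\), the differential \(q_j\) therefore stops being the Jenkins--Strebel differential
of \(\gamma_j\), and the extremal length of \(\gamma_j\) goes up strictly. So the curves
with \(\omega_j\) flat play no part in making the arc locally maximal. We discard them, and
\Cref{critical-arcs} applied to the remaining curves gives a contradiction.
\Cref{finiteness} follows once we show that every local maximum has \(\sys \geq 1/4\).

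The paper is arranged as follows. \S2 collects what we need about quadratic differentials
and Hodge theory, with two examples. \S3 proves \Cref{critical-arcs}. In \S4 we prove
\Cref{definability}, \Cref{local-finiteness} and \Cref{finiteness}, and \S5 treats the
Buser--Sarnak invariant.

\subsection*{AI usage}
This paper was written by an AI system.

\section{Preliminaries}

\subsection{Jenkins--Strebel differentials}

We regard a point of \(\cT_{g,n}\) as a closed surface \(X\) with \(n\) marked points.
Curves and homotopies avoid the marked points. Quadratic differentials may have simple
poles at the marked points, and are holomorphic elsewhere. Let \(M\) be the moduli space of
such surfaces with a level three structure. It is a smooth quasi-projective variety which
carries a universal curve, and its universal cover is \(\cT_{g,n}\). We identify small open
subsets of \(\cT_{g,n}\) with their images in \(M\). Let \(Q \to M\) be the algebraic
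vector bundle of quadratic differentials, which is the cotangent bundle of \(M\).

\begin{theorem}[\cite{jenkins57, strebel84, hubbard-masur79, gardiner84, gardiner-masur91}]
    \label{jenkins-strebel}
    Let \(\gamma\) be an essential simple closed curve.
    \begin{enumerate}
        \item Each \(X \in \cT_{g,n}\) carries a unique quadratic differential
        \(q_\gamma(X)\) whose vertical measured foliation is \(\gamma\) with weight one.
        It presents \(X\) as a Euclidean cylinder of width one, foliated by vertical
        circles homotopic to \(\gamma\), with identifications along the boundary. The
        zeros and marked points lie on the boundary. The circumference and the area both
        equal \(\Ext_X(\gamma)\).
        \item Up to sets of measure zero, the metrics attaining the supremum in
        \eqref{eq-extremal-length} are the positive multiples of \(|q_\gamma(X)|^{1/2}\).
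        \item The section \(q_\gamma\) is continuous. The function
        \(X \mapsto \Ext_X(\gamma)\) is \(C^1\), and its differential is a universal
        non-zero real constant times \(\re q_\gamma(X)\).
    \end{enumerate}
\end{theorem}

We will use three more standard facts from \cite{strebel84, hubbard-masur79}. The vertical
foliation of \(q\) depends continuously on \((X, q)\), as a point of the space of measured
foliations, in which the multicurves with integer weights form a discrete set. A closed
geodesic of \(|q|^{1/2}\) which avoids the zeros and marked points has minimal length in
its homotopy class. Two such geodesics which are homotopic are parallel.

For \(q \neq 0\), let \(\Sigma \subseteq X\) be the set of zeros and marked points; it is
non-empty. Let \(\wh{X} \to X\) be the normalized double cover on which \(q\) becomes the
square of a holomorphic one-form \(\omega\), and let \(\wh\Sigma\) be the preimage of
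\(\Sigma\). The cover is disconnected when \(q\) is already a square. The covering
involution \(\sigma\) satisfies \(\sigma^* \omega = -\omega\), and its fixed points lie in
\(\wh\Sigma\). We write \(\omega\) also for the class in \(H^1(\wh{X}, \C)\), and
\(\omega^{\mathrm{rel}}\) for the class in \(H^1(\wh{X}, \wh\Sigma; \C)\).

Call a morphism from a smooth variety \(Y\) to \(Q\) {\bf equisingular} if the
differentials \(q_y\) are non-zero, the orders of their zeros and their orders at the marked
points are constant, and the covers \(\wh{X}_y\) form a smooth projective family in which
the sets \(\wh\Sigma_y\) are \'etale over \(Y\). By generic smoothness, any morphism from an
irreducible variety which does not land in the zero section is equisingular on a dense
Zariski open subset. In an equisingular family, \(\omega^{\mathrm{rel}}\) depends
holomorphically on \(y\), and locally it determines \((X_y, q_y)\). This is the theorem
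on period coordinates \cite{veech90, masur-smillie91}.

\begin{definition}
    A non-zero quadratic differential is {\bf integral} if
    \(\re \omega^{\mathrm{rel}} \in H^1(\wh{X}, \wh\Sigma; \Z)\).
\end{definition}

\begin{lemma} \label{integral-differentials}
    Each \(q_\gamma(X)\) is integral. The vertical foliation of any integral differential
    is a multicurve with integer weights.
\end{lemma}

\begin{proof}
Integrality means that there is a function \(u: \wh{X} \to \R/\Z\) which vanishes on
\(\wh\Sigma\) and satisfies \(du = \re \omega\). For \(q_\gamma(X)\), the cylinder lifts to
two cylinders of width one. We take \(u\) to be the horizontal coordinate in \((0,1)\) on
each of them, and zero elsewhere.

Conversely, suppose that \(u\) is given. The complement of \(u^{-1}(0)\) is a union of
cylinders of width one, foliated by vertical circles. If \(\sigma\) preserved one of them,
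it would act by a half-turn and have a fixed point there, which is impossible. So each
of these cylinders embeds in \(X\), and their images are dense.
\end{proof}

\subsection{Weight one variations and the Ax--Schanuel theorem}

Let \(V\) be a polarized \(\Z\)-variation of Hodge structures of weight one on a smooth
irreducible quasi-projective variety \(Z\), with polarization \(\pair{\cdot}{\cdot}\). We
give the flat bundle \((\cV, \nabla)\) its canonical algebraic structure. For a family of
curves or Abelian varieties this is the algebraic de Rham structure, and in all cases global
flat sections are algebraic. Let \(J_z\) be the complex structure on \(V_{z,\R}\) for which
\begin{equation*}
    F^1 \cV_z = \{a + i J_z a \mid a \in V_{z,\R}\};
\end{equation*}
it is the inverse of the Weil operator. We write
\begin{equation*}
    (a, b)_z = \pair{a}{J_z b}, \qquad \|\omega\|^2 = i \pair{\omega}{\ol\omega}.
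\end{equation*}
The first of these is an inner product, and \(\|a + iJ_z a\|^2 = 2(a,a)_z\).

Let \(G\) be the \(\Q\)-Zariski closure of the monodromy group at a base point \(z_0\), and
let \(\fg\) be the Lie algebra of \(G(\C)\). For the rest of this subsection, assume that
\(G\) is connected. This can be arranged by a finite \'etale cover.

\begin{lemma} \label{weil-operators}
    Trivialize \(V\) on the universal cover of \(Z\). Then every \(J_z\) normalizes
    \(G_\R\), and \(J_z^{-1} J_{z'} \in G(\R)\) for all \(z, z'\).
\end{lemma}

\begin{proof}
The group \(G\) is semisimple \cite[4.2.9]{deligne71}, so it is the pointwise stabilizer of
the space of \(G\)-invariant tensors on \(V\). By the theorem of the fixed part
\cite[7.22]{schmid73}, each \(J_z\) preserves this space, and acts on it by an operator
independent of \(z\).
\end{proof}

The {\bf period torsor} \(P \to Z\) consists of the isomorphisms
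\(p: \cV_z \to V_{z_0, \C}\) which are a parallel transport followed by an element of
\(G(\C)\). It is an algebraic \(G\)-torsor with an algebraic flat connection
\cite[\S 2]{bakker-tsimerman25}. Over a simply connected open set \(U\), a flat
trivialization identifies \(P\) with \(U \times G(\C)\). We then regard \(p\) as the second
projection, and the leaves of the connection are locally the fibers of \(p\). Let
\(L \subseteq P\) be the leaf formed by the parallel transports themselves.

\begin{theorem}[{\cite[Theorem 1.3]{bakker-tsimerman25}, \cite[Theorem A]{bcfn21}}]
    \label{ax-schanuel}
    Let \(W \subseteq P\) be an irreducible algebraic subvariety, and let \(N\) be an
    irreducible analytic component of \(W \cap L\). If \(\dim W - \dim N < \dim G\), then
    the image of \(N\) lies in a proper closed subvariety of \(Z\).
\end{theorem}

By an {\bf arc} in a complex variety we mean a real analytic map from an open interval.
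The preimage of a closed subvariety under an arc is either discrete or the whole interval.
Hence the Zariski closure of an arc is irreducible, and it does not change if we shrink the
interval. At the cost of shrinking, a Zariski dense arc gives one in any dense Zariski open
subset, and in any connected finite \'etale cover of the smooth locus.

\begin{corollary} \label{submersive}
    Let \(c\) be a Zariski dense arc in \(Z\), let \(\wt{c}\) be a lift of \(c\) to \(L\),
    and let \(W \subseteq P\) be the Zariski closure of \(\wt{c}\). For all \(t\) outside a
    discrete set, \(W\) is smooth at \(\wt{c}(t)\), and \(p: W \to G(\C)\) is a submersion
    there.
\end{corollary}

\begin{proof}
The kernel of \(dp\) is the horizontal distribution, which is algebraic. So there is a
dense Zariski open subset of \(W\) on which \(W\) is smooth and \(p|_W\) has constant rank
\(r\). It contains \(\wt{c}(t)\) for \(t\) outside a discrete set. Near such a point, the
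fiber of \(p|_W\) is a submanifold of \(W \cap L\) of codimension \(r\) in \(W\), and it
contains a piece of \(\wt{c}\). Its image in \(Z\) is therefore Zariski dense, and
\Cref{ax-schanuel} gives \(r = \dim G\).
\end{proof}

\subsection{Two examples}

The first example fixes our normalizations.

\begin{example}
Let \(X = \C/(\Z + \tau\Z)\) with the origin marked, and let \(\gamma\) be a loop parallel
to the real axis. Then \(q_\gamma(X) = -dz^2/(\im \tau)^2\) and
\(\Ext_X(\gamma) = 1/\im \tau\). Thus \(\sys\) is the Hermite invariant of the lattice
\(\Z + \tau\Z\). Its only local maximum on \(\cM_{1,1}\) is the hexagonal torus, with value
\(2/\sqrt{3}\). \qed
\end{example}

The second shows that local maxima need not be isolated for the Buser--Sarnak invariant,
so that the exception in \Cref{buser-sarnak-finiteness} is needed.

\begin{example} \label{example-plateau}
Fix an elliptic curve \(E\), and consider the products \(E \times A'\), where \(A'\) runs
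through the universal family over a level cover of \(\cA_{g-1}\), with \(g \geq 2\). Then
\(\mu(E \times A') = \min(\mu(E), \mu(A'))\). Every \(A'\) with \(\mu(A') > \mu(E)\) gives
a local maximum, and these form a non-empty open set if \(\mu(E)\) is small. \qed
\end{example}

\section{Arcs of critical points in a variation of Hodge structures}

In this section, \(Y\) is a smooth irreducible quasi-projective variety and \(c\) is a
Zariski dense arc in \(Y\). For \(j = 1, \dots, k\), we are given a polarized
\(\Z\)-variation \(V_j\) of weight one on \(Y\), and an algebraic section \(\omega_j\) of
\(F^1 \cV_j\). We assume that
\begin{equation*}
    a_j = \re \omega_j(c(t))
\end{equation*}
is a non-zero flat rational section of \(c^* V_j\). Near any point \(c(t)\), we extend
\(a_j\) to a flat section and set
\begin{equation} \label{eq-h}
    h_j = \frac{|\pair{a_j}{\omega_j}|^2}{\|\omega_j\|^2}.
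\end{equation}
We also consider the algebraic one-forms \(\theta_j = \pair{\omega_j}{\nabla \omega_j}\) on
\(Y\). We trivialize each \(c^* V_j\), and write \(J_t\) and \((\cdot,\cdot)_t\) for the
complex structure and the inner product at \(c(t)\). Thus
\(\omega_j(c(t)) = a_j + iJ_t a_j\).

\begin{lemma} \label{differential-of-h}
    At the point \(c(t)\), we have \(h_j = \frac{1}{2}(a_j, a_j)_t\) and
    \(dh_j = \frac{1}{2} \im \theta_j\).
\end{lemma}

\begin{proof}
Drop the index, and write \(\omega = a + ib\) and \(e = \pair{a}{b} = (a,a)_t\) at \(c(t)\).
Then \(\pair{a}{\omega} = ie\) and \(\|\omega\|^2 = 2e\), so \(h = e/2\). For a tangent
vector \(v\), write \(\nabla_v \omega = \alpha + i\beta\). The numerator of \eqref{eq-h}
has derivative \(2e\pair{a}{\beta}\), and the denominator has derivative
\(2\pair{\alpha}{b} + 2\pair{a}{\beta}\). Hence
\begin{equation*}
    dh(v) = \tfrac{1}{2}\left(\pair{a}{\beta} + \pair{b}{\alpha}\right)
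    = \tfrac{1}{2} \im \pair{\omega}{\nabla_v \omega}. \qedhere
\end{equation*}
\end{proof}

\begin{theorem} \label{critical-arcs}
    Suppose that each \(h_j\) is constant along \(c\), and that at every point of \(c\),
    zero lies in the convex hull of \(dh_1, \dots, dh_k\). Then for some \(j\), the class
    \(a_j\) has finite monodromy orbit, and \(\nabla \omega_j = 0\) on \(Y\).
\end{theorem}

\begin{proof}
Set \(V = V_1 \oplus \cdots \oplus V_k\). Let \(\ol{Y}\) be the complex conjugate variety,
that is, \(Y\) with the opposite complex structure. It carries the conjugate variation
\(V^c\), which has the same local system as \(V\) and the complex structures \(-J_y\). The
\(\ol\omega_j\) are algebraic sections of its Hodge bundle. On \(Y \times \ol{Y}\),
consider the polarizable variation
\begin{equation*}
    H = \mathrm{pr}_1^* V \oplus \mathrm{pr}_2^* V^c.
\end{equation*}
Let \(Z\) be the smooth locus of the Zariski closure of the arc \(t \mapsto (c(t), c(t))\).
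We replace \(Z\) by a finite \'etale cover, so that the algebraic monodromy group \(G\) of
\(H\) on \(Z\) is connected. Along the arc, the fiber of \(H\) is \(V \oplus V\), with
complex structure \((J_t, -J_t)\). Define
\begin{equation*}
    \fd = \{\xi \in \End(V_\R) \mid (\xi, \xi) \in \fg\}.
\end{equation*}
This is a Lie algebra defined over \(\Q\). Its elements preserve each \(V_j\), and they
satisfy \(\pair{\xi a}{b} + \pair{a}{\xi b} = 0\).

Let \(\wt{c}\) be the lift of the arc to the period torsor of \(H\) given by our
trivialization, and let \(W\) be its Zariski closure. Choose a parameter at which
\Cref{submersive} applies, and call it \(t = 0\). Choose \(w_j \geq 0\), not all zero, with
\(\sum w_j\, dh_j = 0\) at \(c(0)\). Since the \(\theta_j\) are complex linear,
\Cref{differential-of-h} gives
\begin{equation} \label{eq-critical}
    \sum_j w_j \theta_j = 0 \quad \text{at } c(0).
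\end{equation}

We first claim that
\begin{equation} \label{eq-moment}
    \sum_j w_j (a_j, \xi a_j)_0 = 0 \quad \text{for all } \xi \in \fd.
\end{equation}
A point of the period torsor is a pair of isomorphisms \(p = (p', p'')\), one for each
summand of \(H\). So we have regular maps \(x_j' = p'(\omega_j)\) and
\(x_j'' = p''(\ol\omega_j)\) from the torsor to the fixed vector space \(V_{j,\C}\). Along
\(\wt{c}\) they equal \(a_j \pm iJ_t a_j\), so that
\begin{equation*}
    x_j' + x_j'' = 2a_j, \qquad \pair{x_j'}{x_j''} = -2i(a_j, a_j)_t = -4i\, h_j(c(t)).
\end{equation*}
Both expressions are constant along \(\wt{c}\), and therefore on \(W\). Thus
\(dx_j'' = -dx_j'\) on \(W\), and
\begin{equation} \label{eq-on-W}
    \pair{x_j'}{dx_j'} - \pair{x_j''}{dx_j''} = -d\pair{x_j'}{x_j''} = 0.
\end{equation}
Let \(\xi \in \fd\). By \Cref{submersive}, there is a tangent vector \(v\) to \(W\) at
\(\wt{c}(0)\) with \(dp(v) = (\xi, \xi)\). Let \(v'\) and \(v''\) be its images in the
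tangent spaces of \(Y\) and \(\ol{Y}\). Since \(p\) is the identity at \(\wt{c}(0)\), we have
\begin{equation*}
    dx_j'(v) = \nabla_{v'} \omega_j + \xi \omega_j, \qquad
    dx_j''(v) = \nabla_{v''} \ol\omega_j + \xi \ol\omega_j.
\end{equation*}
Moreover, \(\pair{\omega_j}{\xi\omega_j} - \pair{\ol\omega_j}{\xi\ol\omega_j}
= 4i\pair{J_0 a_j}{\xi a_j} = -4i(a_j, \xi a_j)_0\). Evaluating \eqref{eq-on-W} on \(v\)
therefore gives
\begin{equation*}
    \theta_j(v') - \ol\theta_j(v'') = 4i(a_j, \xi a_j)_0.
\end{equation*}
Multiply by \(w_j\) and sum over \(j\). The left side vanishes by \eqref{eq-critical} and its
complex conjugate, which proves \eqref{eq-moment}.

Next, we compare the Hodge structures at \(0\) and at \(t\). Put \(u_t = J_0^{-1} J_t\).
Since \((a, b)_t = (a, u_t b)_0\), the operator \(u_t\) is positive and self-adjoint for
\((\cdot,\cdot)_0\). Let \(\xi_t\) be its self-adjoint logarithm. By \Cref{weil-operators},
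\begin{equation*}
    (u_t, u_t) = (J_0, -J_0)^{-1} (J_t, -J_t) \in G(\R).
\end{equation*}
An algebraic group containing a positive self-adjoint operator contains all of its real
powers, so \(\xi_t \in \fd\). The constancy of \(h_j\) says that
\((a_j, e^{\xi_t} a_j)_0 = (a_j, a_j)_0\). Combining this with \eqref{eq-moment}, we obtain
\begin{equation*}
    \sum_j w_j \left(a_j, (e^{\xi_t} - 1 - \xi_t) a_j\right)_0 = 0.
\end{equation*}
But \(e^\lambda - 1 - \lambda > 0\) for every real \(\lambda \neq 0\). Hence every \(\xi_t\)
belongs to
\begin{equation*}
    \fh = \{\xi \in \fd \mid \xi a_j = 0 \text{ whenever } w_j > 0\}.
\end{equation*}

We now produce a constant Hodge substructure. The space \(\fh\) is defined over \(\Q\),
since the \(a_j\) are rational. The adjoint of \(\xi \in \fd\) with respect to
\((\cdot,\cdot)_0\) is \(\xi^* = -J_0^{-1} \xi J_0\), which lies in \(\fd\) by
\Cref{weil-operators}. If \(\xi \in \fh\), then \eqref{eq-moment} applied to \([\xi, \xi^*]\)
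gives \(\sum w_j (\xi^* a_j, \xi^* a_j)_0 = 0\), so that \(\xi^* \in \fh\). Thus \(J_0\)
normalizes \(\fh\). Fix \(j\) with \(w_j > 0\), and let \(F \subseteq V_j\) be the common
kernel of the elements of \(\fh\). Then \(F\) is defined over \(\Q\), it is stable under
\(J_0\), and it contains \(a_j\). As \(\xi_t\) vanishes on \(F\), we have
\(J_t|_F = J_0|_F\) for all \(t\).

It remains to pass from the arc to \(Y\). Regard \((F, J_0)\) as a constant variation on
\(Y\). The inclusion \(\iota: F \to V_j\) is a flat rational class in \(\Hom(F, V_j)\), and
it is a Hodge class along \(c\). By \cite[Corollary 1.3]{cdk95}, the points of \(Y\) at which
some parallel transport of \(\iota\) is a Hodge class form a closed subvariety, which must be
\(Y\). By Baire's theorem and analytic continuation, \(\iota\) and its monodromy translates
are then Hodge classes on the whole universal cover. They lie in a lattice and have the same
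norm, so they are finite in number. Hence \(a_j\) has finite orbit.

On a finite \'etale cover of \(Y\), the class \(a_j\) becomes a global flat section. By the
theorem of the fixed part, \(a_j + iJa_j\) is flat as well, and hence algebraic. It agrees
with \(\omega_j\) along a Zariski dense arc, so it equals \(\omega_j\).
\end{proof}

\section{Local maxima of the extremal length systole}

\subsection{Definability of extremal length}

From now on, definable means definable in \(\Ranexp\), with algebraic varieties carrying
their semialgebraic structure. By van den Dries--Miller \cite{dries-miller94}, this
structure is o-minimal and has analytic cell decomposition. In particular, an infinite
definable set contains an injective arc, and a definable function of one variable is
analytic outside a finite set. We will also use the theorem of Comte--Lion--Rolin
\cite{clr00}: if \(f(x, s)\) is semialgebraic, and integrable in \(s\) for each \(x\), then
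\(x \mapsto \int f(x,s)\, ds\) is definable.

\begin{proposition} \label{definability}
    Let \(\gamma\) be an essential simple closed curve. Every \(X_0 \in \cT_{g,n}\) has a
    neighborhood on which \(X \mapsto q_\gamma(X)\) and \(X \mapsto \Ext_X(\gamma)\) are
    definable.
\end{proposition}

\begin{proof}
Let \(K\) be a small compact semialgebraic neighborhood of \(q_\gamma(X_0)\) in \(Q\),
disjoint from the zero section. By \Cref{integral-differentials}, the vertical foliation of
an integral differential in \(K\) is a multicurve with integer weights. If \(K\) is small
enough, this multicurve must be \(\gamma\), by continuity and discreteness. The integral
differentials in \(K\) are then exactly those of the form \(q_\gamma(X)\). Since
\(q_\gamma\) is continuous, it suffices to show that the set of integral differentials in
\(K\) is definable, and that the area is a definable function on \(K\).

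By Noetherian induction, the complement of the zero section of \(Q\) is a finite union of
equisingular families. By Hardt's theorem \cite{hardt80}, we can therefore partition \(K\)
into finitely many semialgebraic sets \(K'\), over each of which the family of pairs
\((\wh{X}, \wh\Sigma)\) is semialgebraically trivial. Choose semialgebraic paths generating
\(H_1(\wh{X}, \wh\Sigma; \Z)\) in one fiber over \(K'\), and transport them. We obtain
finitely many semialgebraic families of paths \(e_{\nu, q}: [0,1] \to \wh{X}_q\). By
Comte--Lion--Rolin, the periods
\begin{equation*}
    \Pi_\nu(q) = \int_{e_{\nu, q}} \omega
\end{equation*}
are definable on \(K'\). So is the area, which is a fixed real quadratic form in the periods
by the bilinear relations.

We claim that the \(\Pi_\nu\) are bounded. The family of curves \(X\) over \(K\) is compact.
So it is covered by finitely many compact semialgebraic sets, on each of which there is a
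regular function \(z\) with \(|q| \leq C |dz|^2/|z|\) along the fibers. Near a marked point
we take \(z\) to be an equation of that point, and elsewhere any local coordinate on the
fibers. Thus \(|\omega| \leq 2\sqrt{C}\,|d\sqrt{z}|\). Fix a semialgebraic branch of the
square root. Along the relevant parts of \(e_{\nu,q}\), the real and imaginary parts of
\(\sqrt{z}\) form bounded semialgebraic families of functions of one variable. Such functions
are \(C^1\) and monotone on each of a uniformly bounded number of intervals, which cover the
domain up to finitely many points. Hence \(\int |d\sqrt{z}|\) is uniformly bounded, which
proves the claim.

Finally, \(q \in K'\) is integral if and only if every \(\re \Pi_\nu(q)\) is an integer. Only
finitely many integers can occur, so this condition is definable.
\end{proof}

\subsection{Bounding extremal length by periods}

The next lemma relates extremal length to the functions \eqref{eq-h}. Its second part has no
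analogue for Hodge norms, and it is what excludes the behavior seen in
\Cref{example-plateau}.

\begin{lemma} \label{comparison}
    Let \(y \mapsto (X_y, q_y)\) be an equisingular family over \(Y\), and suppose that
    \(q_{y_0} = q_\gamma(X_{y_0})\). Extend \(a = \re \omega(y_0)\) to a flat section near
    \(y_0\), and set \(h = |\pair{a}{\omega}|^2 / \|\omega\|^2\). The following hold on a
    small connected neighborhood \(U\) of \(y_0\).
    \begin{enumerate}
        \item We have \(h(y) \leq \Ext_{X_y}(\gamma)\), with equality at \(y_0\).
        \item Suppose that \(\nabla \omega = 0\) and that \(X_y\) is not constant on \(U\).
        Then \(\Ext_{X_y}(\gamma) > \Ext_{X_{y_0}}(\gamma)\) on a dense open subset of \(U\).
    \end{enumerate}
\end{lemma}

\begin{proof}
Choose a vertical circle inside the cylinder of \(q_{y_0}\). For \(y\) near \(y_0\), it
persists as a closed geodesic \(\gamma_y\) of \(|q_y|^{1/2}\) avoiding \(\Sigma_y\), and
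this geodesic minimizes length in the class of \(\gamma\). Its length is
\(|\int_{\wh\gamma} \omega(y)|\), where \(\wh\gamma\) is either of its lifts to
\(\wh{X}_y\). With \(u\) as in the proof of \Cref{integral-differentials}, the class
\(a = [du]\) is Poincar\'e dual to a level set of \(u\), which is
\(\wh\gamma - \sigma_* \wh\gamma\) for a suitable orientation. Hence
\begin{equation*}
    \pair{a}{\omega(y)} = 2\int_{\wh\gamma} \omega(y), \qquad
    \area(q_y) = \tfrac{1}{4} \|\omega(y)\|^2.
\end{equation*}
So \(h(y)\) is the ratio in \eqref{eq-extremal-length} for the metric \(|q_y|^{1/2}\).
Together with \Cref{jenkins-strebel}, this proves (1).

Now suppose that \(\nabla \omega = 0\). Then the period of \(\wh\gamma\) and the area are
constant. So \(\gamma_y\) is vertical for \(q_y\), and
\begin{equation*}
    h(y) = \area(q_y) = \Ext_{X_{y_0}}(\gamma).
\end{equation*}
Suppose that equality holds in (1) at a point \(y\). By the uniqueness of the extremal
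metric, the meromorphic function \(q_y/q_\gamma(X_y)\) has constant modulus, so it is a
constant \(\lambda\). The two differentials have the same area, so \(|\lambda| = 1\). The
geodesic \(\gamma_y\) is parallel to the vertical circles of \(q_\gamma(X_y)\), so it is
vertical for both differentials, and \(\lambda > 0\). Thus \(q_y = q_\gamma(X_y)\), and
\(q_y\) is integral. If \(U\) is small, this forces
\begin{equation} \label{eq-relative}
    \re \omega^{\mathrm{rel}}(y) = \re \omega^{\mathrm{rel}}(y_0).
\end{equation}
Since \(X_y\) is not constant, neither is the holomorphic map \(\omega^{\mathrm{rel}}\), and
so neither is its real part. Hence \eqref{eq-relative} defines a proper real analytic subset
of \(U\). Outside this subset, the inequality in (1) is strict.
\end{proof}

\subsection{Proof of the main theorem}

We will use the following elementary fact several times. Suppose that finitely many \(C^1\)
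functions agree at a point, and that their minimum has a local maximum there. Then zero lies
in the convex hull of their differentials, for otherwise some direction would increase all
of them.

\begin{theorem} \label{local-finiteness}
    Let \(\gamma_1, \dots, \gamma_k\) be essential simple closed curves, and let
    \(\kappa_1, \dots, \kappa_k\) be positive real numbers. The function
    \(f(X) = \min_j \kappa_j \Ext_X(\gamma_j)\) on \(\cT_{g,n}\) has only finitely many
    local maxima in any compact set.
\end{theorem}

\begin{proof}
By \Cref{definability}, each point of \(\cT_{g,n}\) has an open neighborhood on which \(f\)
and all the \(q_{\gamma_j}\) are definable. The local maxima in this neighborhood form a
definable set. Suppose that it is infinite. Then it contains an injective definable arc
\(X(t)\), and after shrinking the interval,
\begin{equation*}
    c(t) = \left(X(t), q_{\gamma_1}(X(t)), \dots, q_{\gamma_k}(X(t))\right)
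\end{equation*}
is an arc in the total space of \(Q^{\oplus k}\). We may assume that the set of indices
attaining the minimum is independent of \(t\). The other indices do not affect \(f\) near the
arc, so we discard them. The \(C^1\) function \(f(X(t))\) has a local maximum at every \(t\),
so it is a constant \(m\).

Let \(Y\) be a smooth dense Zariski open subset of the Zariski closure of \(c\), on which
all \(k\) projections to \(Q\) are equisingular. Shrink the interval so that \(c\) lands in
\(Y\). The first cohomology of the \(j\)-th family of double covers is a polarized variation
\(V_j\) on \(Y\), and it comes with an algebraic section \(\omega_j\) of \(F^1 \cV_j\). By
\Cref{integral-differentials}, the class \(a_j = \re \omega_j(c(t))\) is integral. It is
continuous in \(t\), and hence flat. So we are in the setting of \S3, and
\(\kappa_j h_j = m\) along \(c\) by \Cref{comparison}(1).

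Let \(S\) be the set of indices \(j\) for which \(\nabla \omega_j\) is not identically zero
on \(Y\). Fix \(t\), and let \(U \subseteq Y\) be a small connected neighborhood of \(c(t)\),
so that \(f(X_y) \leq m\) on \(U\). The surface \(X_y\) is not constant on \(U\), since the
arc \(X(t)\) is injective. By \Cref{comparison}(2), there is a dense open subset of \(U\) on
which
\begin{equation*}
    \kappa_j \Ext_{X_y}(\gamma_j) > m \quad \text{for all } j \notin S.
\end{equation*}
On this subset, the minimum defining \(f(X_y)\) must be attained by an index in \(S\). Thus
\(S\) is non-empty, and by \Cref{comparison}(1),
\begin{equation*}
    \min_{j \in S} \kappa_j h_j(y) \leq \min_{j \in S} \kappa_j \Ext_{X_y}(\gamma_j) \leq m.
\end{equation*}
By continuity, \(\min_{j \in S} \kappa_j h_j \leq m\) on all of \(U\), with equality at
\(c(t)\). Hence zero lies in the convex hull of the \(dh_j\), \(j \in S\), at \(c(t)\).

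As \(t\) was arbitrary, \Cref{critical-arcs} applies to the indices in \(S\). It provides an
index \(j \in S\) with \(\nabla \omega_j = 0\), contradicting the definition of \(S\).
\end{proof}

Only finitely many homotopy classes on \(X\) have extremal length below a given bound
\cite[Lemma 3.1]{fmv21}, and a \(K\)-quasiconformal map changes extremal lengths by a factor
of at most \(K\). So on a neighborhood of \(X\), the function \(\sys\) is the minimum of the
extremal lengths of the finitely many systoles of \(X\). It remains to keep the local maxima
away from infinity.

\begin{lemma} \label{thick-part}
    If \(X\) is a local maximum of \(\sys\), then \(\sys(X) \geq 1/4\).
\end{lemma}

\begin{proof}
By \Cref{jenkins-strebel}(3), there are weights \(w_\gamma \geq 0\) with sum one, indexed by
the systoles of \(X\), such that \(\sum w_\gamma q_\gamma = 0\). Suppose that
\(\varepsilon = \sys(X) < 1/4\). The cylinder of \(q_\gamma\) has width one and circumference
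\(\varepsilon\). Let \(R_\gamma\) be the part of it where the horizontal coordinate \(x\) lies
in \((\varepsilon, 1 - \varepsilon)\). Then
\begin{equation*}
    \int_{R_\gamma} |q_\gamma| = \varepsilon(1 - 2\varepsilon), \qquad
    \int_{X \smallsetminus R_\gamma} |q_\gamma| = 2\varepsilon^2.
\end{equation*}

We claim that the \(R_\gamma\) are pairwise disjoint. The complete hyperbolic metric of the
cylinder has density \(\pi/\sin(\pi x)\). By the Schwarz lemma, each vertical circle in
\(R_\gamma\) has length at most
\begin{equation*}
    \frac{\pi\varepsilon}{\sin(\pi\varepsilon)} < \frac{\pi}{2} < 2\operatorname{arcsinh} 1
\end{equation*}
in the hyperbolic metric of the punctured surface. Two loops shorter than
\(2\operatorname{arcsinh} 1\) through a common point generate a cyclic group
\cite[Theorem 8.3.1]{beardon83}. Essential simple closed curves are primitive, so \(R_\gamma\)
and \(R_\delta\) can only meet if \(\gamma = \delta\).

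On \(R_\gamma\), we have \(w_\gamma |q_\gamma| \leq \sum_{\delta \neq \gamma} w_\delta |q_\delta|\).
Integrating over \(R_\gamma\) and summing over \(\gamma\) gives
\begin{equation*}
    \varepsilon(1 - 2\varepsilon) \leq
    \sum_\delta w_\delta \int_{X \smallsetminus R_\delta} |q_\delta| = 2\varepsilon^2,
\end{equation*}
which contradicts \(\varepsilon < 1/4\).
\end{proof}

\begin{theorem} \label{finiteness}
    The extremal length systole has finitely many local maxima on \(\cM_{g,n}\), and each
    of them is strict.
\end{theorem}

\begin{proof}
A simple closed geodesic of hyperbolic length \(\ell\) has extremal length at most
\(\frac{1}{2} \ell e^{\ell/2}\) \cite{maskit85}. By Mumford's compactness criterion
\cite{mumford71}, the set \(\{\sys \geq 1/4\}\) is therefore compact in \(\cM_{g,n}\), and by
\Cref{thick-part} it contains every local maximum. By \Cref{local-finiteness}, each of its
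points has a neighborhood containing only finitely many local maxima. This proves finiteness.

If \(\sys \leq \sys(X)\) on an open neighborhood of \(X\), then every point of this
neighborhood at which equality holds is again a local maximum. There are finitely many such
points, so \(X\) is a strict local maximum.
\end{proof}

\begin{remark}
The proof gives no bound on the number of local maxima. It also uses maximality, and not
only criticality, when it discards the indices outside \(S\). We make no claim that the other
critical points of \(\sys\) are isolated.
\end{remark}

\section{Local maxima of the Buser--Sarnak invariant}

Let \(A \to B\) be a principally polarized Abelian scheme of relative dimension \(g\), and
let \(V\) be the local system of its first cohomology groups. In the notation of \S2,
\begin{equation*}
    \mu(A_b) = \min \{(a, a)_b \mid 0 \neq a \in V_{b, \Z}\}.
\end{equation*}

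\begin{lemma} \label{mu-definable}
    The function \(b \mapsto \mu(A_b)\) is definable on \(B\).
\end{lemma}

\begin{proof}
The map from Siegel's fundamental domain onto \(\cA_g\) is definable
\cite{peterzil-starchenko13}, and the moduli map \(B \to \cA_g\) is algebraic. So it suffices
to treat the fundamental domain. There, reduction theory shows that the Gram matrix of the
standard basis is comparable to a diagonal matrix, with constants depending only on \(g\).
The coordinates of a shortest vector are therefore bounded, and \(\mu\) is the minimum of
finitely many semialgebraic functions.
\end{proof}

\begin{theorem} \label{buser-sarnak-finiteness}
    Let \(A \to B\) be a principally polarized Abelian scheme over a complex
    quasi-projective variety, whose moduli map has finite fibers. All but finitely many
    local maxima of \(b \mapsto \mu(A_b)\) lie on a positive-dimensional irreducible
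    subvariety of \(B\) over which the fibers have a common non-zero isogeny factor.
\end{theorem}

\begin{proof}
By \Cref{mu-definable}, the set of local maxima is a finite union of analytic cells. So all
but finitely many of its points lie on an injective arc \(b(t)\) of local maxima. We show
that the Zariski closure \(B'\) of such an arc has the required property.

After shrinking the interval, the shortest vectors \(a_1, \dots, a_k\) are independent of
\(t\). Their common norm is an analytic function of \(t\) with a local maximum at every
point, so it is constant. Consider the arc
\begin{equation*}
    c(t) = \left(b(t), a_1 + iJ_t a_1, \dots, a_k + iJ_t a_k\right)
\end{equation*}
in the total space of \((F^1 \cV)^{\oplus k}\). Let \(Y\) be the smooth locus of its Zariski
closure, and shrink the interval so that \(c\) lands in \(Y\). Let each \(V_j\) be the
pullback of \(V\), and let \(\omega_j\) be the \(j\)-th tautological section. For \(y\) near
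the arc, put \(\eta_j = a_j + iJ_y a_j\). Then
\(\pair{a_j}{\omega_j} = \frac{1}{2} \pair{\ol\eta_j}{\omega_j}\), and the Cauchy--Schwarz
inequality gives
\begin{equation*}
    h_j(y) \leq \tfrac{1}{4} \|\eta_j\|^2 = \tfrac{1}{2} (a_j, a_j)_y,
\end{equation*}
with equality along \(c\). Near each point of the arc, \(\mu\) is the minimum of the
\((a_j, a_j)\). So each \(c(t)\) is a local maximum of \(\min_j h_j\), and
\Cref{critical-arcs} applies.

Thus \(V\) has a non-zero fixed part on a finite \'etale cover of \(Y\). Over this cover,
there is then a homomorphism with finite kernel from a constant non-zero Abelian variety
\(A_0\) to the pullback of \(A\). Such homomorphisms specialize, and \(Y\) dominates \(B'\).
So \(A_0\) is an isogeny factor of every fiber over \(B'\).
\end{proof}

\begin{corollary} \label{simple-jacobians}
    For each \(g \geq 2\), only finitely many curves with simple Jacobian are local
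    maxima of the Buser--Sarnak invariant on \(\cM_g\).
\end{corollary}

\begin{proof}
Apply \Cref{buser-sarnak-finiteness} to the universal Jacobian over \(M\), with \(n = 0\).
Its moduli map has finite fibers by Torelli's theorem. An isogeny class in \(\cA_g\) is
countable, so a common isogeny factor over a positive-dimensional subvariety has dimension
less than \(g\). Hence no Jacobian over that subvariety is simple.
\end{proof}

We do not know whether the simplicity hypothesis can be dropped.

\begin{question}
    Can the Buser--Sarnak invariant have a non-isolated local maximum on \(\cM_g\)?
\end{question}

\begin{thebibliography}{BCFN21}

\bibitem[ACZ20]{acz20}
Y.~Andr\'e, P.~Corvaja, and U.~Zannier.
The Betti map associated to a section of an abelian scheme.
{\em Invent. Math.}, 222:161--202, 2020.

\bibitem[Akr03]{akrout03}
H.~Akrout.
Singularit\'es topologiques des systoles g\'en\'eralis\'ees.
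{\em Topology}, 42:291--308, 2003.

\bibitem[Bav97]{bavard97}
C.~Bavard.
Systole et invariant d'Hermite.
{\em J. Reine Angew. Math.}, 482:93--120, 1997.

\bibitem[Bav05]{bavard05}
C.~Bavard.
Th\'eorie de Vorono\"\i{} g\'eom\'etrique. Propri\'et\'es de finitude pour les familles de
r\'eseaux et analogues.
{\em Bull. Soc. Math. France}, 133:205--257, 2005.

\bibitem[BCFN21]{bcfn21}
D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, and J.~Nagloo.
A differential approach to Ax--Schanuel, I.
arXiv:2102.03384.

\bibitem[Bea83]{beardon83}
A.~F. Beardon.
{\em The geometry of discrete groups}.
Springer, 1983.

\bibitem[BS94]{buser-sarnak94}
P.~Buser and P.~Sarnak.
On the period matrix of a Riemann surface of large genus.
{\em Invent. Math.}, 117:27--56, 1994.

\bibitem[BT22]{bakker-tsimerman25}
B.~Bakker and J.~Tsimerman.
Functional transcendence of periods and the geometric Andr\'e--Grothendieck period
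conjecture.
arXiv:2208.05182.

\bibitem[CDK95]{cdk95}
E.~Cattani, P.~Deligne, and A.~Kaplan.
On the locus of Hodge classes.
{\em J. Amer. Math. Soc.}, 8:483--506, 1995.

\bibitem[CLR00]{clr00}
G.~Comte, J.-M. Lion, and J.-P. Rolin.
Nature log-analytique du volume des sous-analytiques.
{\em Illinois J. Math.}, 44:884--888, 2000.

\bibitem[Del71]{deligne71}
P.~Deligne.
Th\'eorie de Hodge, II.
{\em Publ. Math. IH\'ES}, 40:5--57, 1971.

\bibitem[DM94]{dries-miller94}
L.~van den Dries and C.~Miller.
On the real exponential field with restricted analytic functions.
{\em Israel J. Math.}, 85:19--56, 1994.

\bibitem[FMV21]{fmv21}
M.~Fortier Bourque, D.~Mart\'inez-Granado, and F.~Vargas Pallete.
The extremal length systole of the Bolza surface.
arXiv:2105.03871.

\bibitem[FR18]{fortier-bourque-rafi18}
M.~Fortier Bourque and K.~Rafi.
Non-convex balls in the Teichm\"uller metric.
{\em J. Differential Geom.}, 110:379--412, 2018.

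\bibitem[Gar84]{gardiner84}
F.~P. Gardiner.
Measured foliations and the minimal norm property for quadratic differentials.
{\em Acta Math.}, 152:57--76, 1984.

\bibitem[GM91]{gardiner-masur91}
F.~P. Gardiner and H.~Masur.
Extremal length geometry of Teichm\"uller space.
{\em Complex Variables Theory Appl.}, 16:209--237, 1991.

\bibitem[GMST24]{gmst24}
S.~Grushevsky, G.~Mondello, R.~Salvati Manni, and J.~Tsimerman.
Compact subvarieties of the moduli space of complex abelian varieties.
arXiv:2404.06009.

\bibitem[Har80]{hardt80}
R.~M. Hardt.
Semi-algebraic local-triviality in semi-algebraic mappings.
{\em Amer. J. Math.}, 102:291--302, 1980.

\bibitem[HM79]{hubbard-masur79}
J.~Hubbard and H.~Masur.
Quadratic differentials and foliations.
{\em Acta Math.}, 142:221--274, 1979.

\bibitem[Jen57]{jenkins57}
J.~A. Jenkins.
On the existence of certain general extremal metrics.
{\em Ann. of Math.}, 66:440--453, 1957.

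\bibitem[KN79]{kempf-ness79}
G.~Kempf and L.~Ness.
The length of vectors in representation spaces.
In {\em Algebraic geometry (Copenhagen, 1978)}, Lecture Notes in Math. 732, pages 233--243.
Springer, 1979.

\bibitem[LS12]{liu-su12}
L.~Liu and W.~Su.
Variation of extremal length functions on Teichm\"uller space.
arXiv:1210.0743.

\bibitem[Mas85]{maskit85}
B.~Maskit.
Comparison of hyperbolic and extremal lengths.
{\em Ann. Acad. Sci. Fenn. Ser. A I Math.}, 10:381--386, 1985.

\bibitem[MS91]{masur-smillie91}
H.~Masur and J.~Smillie.
Hausdorff dimension of sets of nonergodic measured foliations.
{\em Ann. of Math.}, 134:455--543, 1991.

\bibitem[Mum71]{mumford71}
D.~Mumford.
A remark on Mahler's compactness theorem.
{\em Proc. Amer. Math. Soc.}, 28:289--294, 1971.

\bibitem[PS13]{peterzil-starchenko13}
Y.~Peterzil and S.~Starchenko.
Definability of restricted theta functions and families of abelian varieties.
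{\em Duke Math. J.}, 162:731--765, 2013.

\bibitem[Sch73]{schmid73}
W.~Schmid.
Variation of Hodge structure: the singularities of the period mapping.
{\em Invent. Math.}, 22:211--319, 1973.

\bibitem[Sch93]{schmutz93}
P.~Schmutz.
Riemann surfaces with shortest geodesic of maximal length.
{\em Geom. Funct. Anal.}, 3:564--631, 1993.

\bibitem[Str84]{strebel84}
K.~Strebel.
{\em Quadratic differentials}.
Springer, 1984.

\bibitem[Vee90]{veech90}
W.~A. Veech.
Moduli spaces of quadratic differentials.
{\em J. Analyse Math.}, 55:117--171, 1990.

\bibitem[Vor08]{voronoi08}
G.~Voronoi.
Nouvelles applications des param\`etres continus \`a la th\'eorie des formes quadratiques.
Premier m\'emoire.
{\em J. Reine Angew. Math.}, 133:97--178, 1908.

\end{thebibliography}

\end{document}
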